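# $SL_n$ skein algebras of surfaces are free and have no zero divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $n$ and every compact connected oriented surface, closed or not, the skein algebra of $SL_n$ webs is free over $\mathbb Z[q^{\pm1/n}]$. It has no zero divisors after specialization to any integral domain. This extends the theorems of Przytycki and Przytycki–Sikora on the Kauffman bracket to all ranks, including all roots of unity and all characteristics. We also identify the skein algebra of a closed surface of genus at least two with a quantum Hamiltonian reduction for every $q$, and deduce the unicity theorem in all ranks.

## 1. Introduction

Fix $n\ge2$, and put $R=\mathbb Z[v^{\pm1}]$ and $q=v^n$. Let $\mathcal T$ be the $R$-linear ribbon category of tensor products of the quantum exterior powers $\Lambda^i$ $(0\le i\le n)$ and their duals. It is the category of $SL_n$ webs [CKM, El].

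For a compact connected oriented surface $\Sigma$, let $\mathrm{Sk}(\Sigma)$ be the module spanned by webs in $\Sigma\times[0,1]$, modulo the relations that hold in a ball. The product stacks the first factor above the second. A subscript $k$ denotes base change to a commutative $R$-algebra $k$.

**Theorem A.** *For every $n$ and $\Sigma$:*

1. *$\mathrm{Sk}(\Sigma)$ is a free $R$-module.*
2. *$\mathrm{Sk}_k(\Sigma)$ has no zero divisors, for every integral domain $k$ and every $v\in k^\times$.*

For closed $\Sigma$, let $A$ be the internal skein algebra of $\Sigma$ minus a disc, and let $O\to A$ be its quantum moment map. Both are recalled below.

**Theorem B.** *Let $\Sigma$ be closed of genus at least two. Let $k$ be any field, with any $v\in k^\times$. Then $\mathrm{Tor}_i^{O_k}(k,A_k)=0$ for $i>0$, the module $M_k=k\otimes_{O_k}A_k$ has a good filtration, and*
$$\mathrm{Sk}_k(\Sigma)\cong M_k^{\rm inv}.$$
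*At $v=1$ this is $k[\mathrm{Hom}(\pi_1\Sigma,SL_n)]^{SL_n}$, in every characteristic.*

**Corollary C (unicity).** *Let $k$ be algebraically closed and let $v$ be a root of unity. For every $\Sigma$, the algebra $\mathrm{Sk}_k(\Sigma)$ is a finitely generated domain, finite over its centre. Over a dense open set of central characters, each character belongs to exactly one irreducible representation, and these representations all have the same dimension.*

### Previous results

* For $n=2$, freeness is due to Przytycki [Pr], the absence of zero divisors to Przytycki and Sikora [PS], and unicity to Frohman, Kania-Bartoszyńska and Lê [FKL].
* For $n=3$, Sikora and Westbury [SW] found a basis. Sun and Wang [SuW] recently gave it coordinates on closed surfaces.
* For general $n$, Queffelec [Qu] studied annular webs through affine skew Howe duality and asked for a faithful representation-theoretic model. Cautis and Kamnitzer [CK] gave one over $\mathbb C(q)$. Cremaschi and Douglas [CD] gave a web basis for the skein algebra of the annulus.
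* For surfaces with boundary, Baseilhac, Faitg and Roche [BFR] proved the domain property at generic $q$. Lê and Yu [LY] proved it for stated skein algebras of bordered surfaces.
* The torus at generic $q$ is treated in [GJV]. The isomorphism in Theorem B is known in the semisimple setting [Si, BBJ, Co].

To my knowledge, neither part of Theorem A was known for any closed surface of genus at least two when $n\ge4$. Our proof of freeness does not produce a distinguished basis. Sikora's $n$-valent webs give the same skein module when $[1],\dots,[n]$ are invertible [Po]. We make no claim about that version otherwise.

### Method

We first prove flatness by a depth argument over the Frobenius centre. We then cut along a separating curve. After the eigenvalues of that curve are adjoined, the annular web category becomes semisimple and the skein algebra becomes graded by the weight lattice. A leading-term computation controls the graded pieces. The torus needs a separate argument, which uses the duality of [Qu].

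Several ideas are borrowed: the algebras $A$ from [AGS, BBJ], the use of quantum Frobenius from [GaJS], and toric degenerations from [Ca, LY]. Diagonalizing curve operators was used for $n=2$ in [DS].

## 2. Standard inputs

Let $X\supset Q$ be the weight and root lattices, $X^+$ the dominant weights, $\varpi_i$ the fundamental weights and $W$ the Weyl group. Put
$$r=n-1,\qquad d=n^2-1,\qquad \lambda^*=-w_0\lambda,\qquad \operatorname{ht}\lambda=(\lambda,2\rho).$$
Let $\mathcal C_k$ be the category of integrable modules over Lusztig's form $U$ of $U_q(\mathfrak{sl}_n)$, or equivalently of comodules over $H=\mathcal O_q(SL_n)$. We normalize the braiding so that
$$c(x\otimes y)=q^{(\mathrm{wt}\,x,\mathrm{wt}\,y)}\,y\otimes x+\textstyle\sum y'\otimes x',\qquad \mathrm{wt}\,y'<\mathrm{wt}\,y.\tag{2.1}$$
Write $\Delta(\lambda)$ and $\nabla(\lambda)$ for the Weyl and dual Weyl modules. A module is *good* if it has a finite or countable ascending filtration with quotients $\nabla(\lambda)$.

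The next three facts hold over $R$ and after base change [APW, RH, Lu1, Ka, Do].

**(G1)** $\mathrm{Ext}^i(\Delta(\lambda),\nabla(\mu))$ is the ground ring if $i=0$ and $\lambda=\mu$, and is zero otherwise. Over a field, a module $N$ of countable dimension is good if and only if $\mathrm{Ext}^1(\Delta(\lambda),N)=0$ for all $\lambda$.

**(G2)** Tensor products of good modules are good. Each object of $\mathcal T$ is isomorphic to some $T_\lambda=\bigotimes_i(\Lambda^i)^{\otimes\lambda_i}$, where $\lambda=\sum\lambda_i\varpi_i$. There is a surjection $T_\lambda\to\nabla(\lambda)$ with good kernel, and an injection $\Delta(\lambda)\to T_\lambda$ with $\Delta$-filtered cokernel. Hence, for good $N$, the module $\mathrm{Hom}(T_\lambda,N)$ is free and commutes with base change.

**(G3)** $H$ is the coend of $Y^*\otimes Y$ over modules $Y$ that are free of finite rank. Its filtration by highest weights has quotients $\nabla(\lambda^*)\boxtimes\nabla(\lambda)$. The matrix coefficients of a module whose weights are all $\le\lambda$ lie in the step $H_{\le\lambda}$.

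**(G4) Standard monomials.** The flag algebra $\bigoplus_\lambda\nabla(\lambda)\subset\mathcal O_q(M_n)$ has a basis of standard monomials $e_P$ in the quantum flag minors. Here $P$ runs over semistandard tableaux with entries at most $n$ and at most $r$ rows.

Record $P$ by the numbers $p_{ij}$ of entries $j$ in row $i$. Tableaux are then the lattice points of the Gelfand–Tsetlin cone, and can be added. With $u(P)=-\sum p_{ij}(j-i)^2$ we have
$$e_Pe_{P'}=(\text{unit})\,e_{P+P'}+(\text{terms with smaller }u).$$
Indeed, give the generator $t_{ij}$ of $\mathcal O_q(M_n)$ degree $-(j-i)^2$. The associated graded ring is a quantum affine space, and the leading term of each minor is its diagonal term.

**(G5) Frobenius.** Let $k$ be a field in which $q^2$ has finite order $\ell$, and put $G=PGL_n$. There is an exact, fully faithful ribbon functor $\mathrm{Fr}:\mathrm{Rep}_kG\to\mathcal C_k$ that multiplies weights by $\ell$. Its image is closed under subquotients and has trivial double braiding with every module. On modules with weights in $Q$, the forgetful functor can be twisted by a bicharacter so that it restricts to the usual one on $\mathrm{Rep}_kG$ and turns braiding with $\mathrm{Fr}\,Y$ into the flip.

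No condition on $\ell$ is needed. In the Dipper–Donkin form of quantum $GL_n$, a bicharacter twist of the usual form, the $\ell$th powers of the matrix entries define a central Hopf subalgebra $k[GL_n]$ [Do, §3.2]. The Hecke $R$-matrix sends the diagonal entries to diagonal matrices with entries $1$ and $q^2$. It sends the other entries to square-zero matrices divisible by $q^2-1$. So it pairs trivially with the $\ell$th powers. Restricting to modules of degree zero gives (G5).

We also use the standard fact that cutting a thickened surface expresses its skein module as a coend over the skein category of the cut [Co, GJS].

**Lemma 2.1.** *Let $\Phi$ be a linear functor on good $U^{\otimes m}$-modules that preserves short exact sequences and ascending unions. For good $N$, the natural map*
$$\int^{T\in\mathcal T^{\boxtimes m}}\Phi(T)\otimes\mathrm{Hom}(T,N)\longrightarrow\Phi(N)$$
*is bijective.*

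*Proof.* Both sides commute with unions and are right exact on short exact sequences of good modules. By (G1) and (G2), a good module of finite rank is a quotient of a finite sum of objects $T$, with good kernel. Apply this twice and use the Yoneda lemma. ∎

Degree filtrations below are increasing, exhaustive and indexed by a discrete subgroup of $\mathbb Q$. We write $\sigma(y)$ for the symbol of $y$ in the associated graded module.

**Lemma 2.2.** *Let $Z'$ be a filtered commutative ring with $\mathrm{gr}\,Z'$ a domain. Let $N$ be a filtered $Z'$-module with degrees bounded below. Suppose that $\mathrm{gr}\,N$ is finitely generated and killed by $\sigma(z)$. Then $N$ is killed by an element whose symbol is a power of $\sigma(z)$.*

*Proof.* Lift homogeneous generators to elements $y_a$. Then $zy_a=\sum_b z_{ab}y_b$ with $\deg z_{ab}+\deg y_b<\deg z+\deg y_a$. Take $\det(z\delta_{ab}-z_{ab})$. ∎

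## 3. Surfaces with boundary

Suppose $\partial\Sigma\ne\emptyset$, and mark a boundary interval, called the *gate*. Present $\Sigma$ as a disc with $s$ bands. Number the $m=2s$ ends of the bands, called *slots*, starting from the gate.

Put $A=A(\Sigma)=H^{\otimes s}$, with $U$ acting diagonally on the slots in this order. An element is represented by a module on each band and a vector in the tensor product of the $m$ slot labels. By (G2) and (G3), $A$ is good.

Cut the bands off the disc. A band with end labels $T,T'$ contributes
$$\mathrm{Hom}(T\otimes T',\mathbf 1)=\mathrm{Hom}_{U\otimes U}(T\boxtimes T',H).$$
So Lemma 2.1 identifies the skein module with label $V$ at the gate with $\mathrm{Hom}(V,A)$. In particular $\mathrm{Sk}(\Sigma)=A^{\rm inv}$.

Stacking makes $A$ an algebra in $\mathcal C_R$. Its product first shuffles $T_1\cdots T_mT'_1\cdots T'_m$ to $T_1T'_1\cdots T_mT'_m$ using $c$. For each band it then applies one braiding inside one of the two slots. The skein category of $\Sigma$ has morphism spaces
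$$\mathrm{Hom}(V,V'\otimes A)=\mathrm{Hom}_A(V\otimes A,V'\otimes A).\tag{3.1}$$
Embeddings of surfaces that preserve the gate induce algebra maps. The product and these maps are given by tangles, which make sense for all labels of finite rank.

Let $\Gamma_+$ be the monoid of tuples $\gamma=(P_1,\dots,P_m)$ of tableaux with dual shapes at the two ends of each band. It is the set of lattice points of a rational cone in a lattice $\Gamma$ of rank $sd$. It is generated by the tuples that consist of one pair of columns on one band.

By (G3) and (G4), $A$ has a basis $b_\gamma$ lifting the tensors $\bigotimes_j e_{P_j}$. We choose it homogeneous for the weight in each slot. If $P_j$ has shape $\lambda_j$ and weight $\mu_j$, put
$$w_1(\gamma)=\sum_j\operatorname{ht}\lambda_j,\qquad w_2(\gamma)=\sum_j(m-j)\operatorname{ht}\mu_j,\qquad w_3(\gamma)=\sum_j u(P_j).$$

**Lemma 3.1.** *The product $b_\gamma b_{\gamma'}$ is a unit times $b_{\gamma+\gamma'}$ plus a combination of other $b_\eta$. For each such $\eta$, the values $w_1$ and $w_2$ are at most those of $\gamma+\gamma'$. If both are equal, then $w_3$ is smaller.*

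*Proof.* By (G3), $w_1$ cannot increase. A correction term of (2.1) in the shuffle lowers the weight of an earlier slot and raises that of a later slot. It therefore decreases $w_2$. A braiding inside one slot acts by a unit on the top quotient $\nabla(\lambda_j+\lambda'_j)$. What remains is, up to a unit, the slotwise product in the flag algebra. Apply (G4). ∎

Refine the lexicographic order on $(w_1,w_2,w_3)$ to a total order on $\Gamma_+$ compatible with addition. The usual leading-term arguments now show the following.

* $A_k$ is a domain if $k$ is a domain, and is noetherian if $k$ is noetherian.
* *Generic freeness:* if $k$ is a noetherian domain, a finitely generated $A_k$-module becomes free over $k$ after one nonzero element of $k$ is inverted.

Together with (G2), this proves Theorem A when $\partial\Sigma\neq\emptyset$.

**Lemma 3.2.** *Let $w=L_1w_1+L_2w_2+w_3$ with rational $L_1\gg L_2\gg1$. Then $A$ has an algebra filtration for which $\mathrm{gr}\,A$ is the monoid algebra of $\Gamma_+$, twisted by units and graded by $w$.*

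*Proof.* For each $\gamma$, choose a word in the generators of $\Gamma_+$ with sum $\gamma$. Let $b'_\gamma$ be the corresponding product in $A$. These elements form a basis with the same leading terms as the $b_\gamma$, up to units.

The monoid $\Gamma_+$ is finitely presented. Each defining relation lifts to an identity
$$\text{word}=(\text{unit})\cdot\text{word}+\text{a combination of lexicographically smaller }b'_\eta.$$
Choose $L_1,L_2$ so that $w$ is positive on the generators and is smaller on these finitely many $\eta$. By induction on $w$, every word with sum $\gamma$ is a unit times $b'_\gamma$ plus terms of smaller $w$. Give $b'_\gamma$ degree $w(\gamma)$. ∎

## 4. The annulus

Let $\mathcal A$ be the skein category of the annulus. Its morphisms are skeins in $S^1\times[0,1]^2$ running between two opposite sides of the square. We regard that direction as radial and the other as height, except in §5, where the roles are exchanged. Cutting the circle gives
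$$\mathcal A(V,V')=\int^{T}\mathrm{Hom}(T\otimes V,V'\otimes T).$$
Write $[T,\phi]$ for the class of $\phi$. A circle labelled $T$ lying above all strands is $[T,c_{T,V}]$. One lying below them is $[T,c_{V,T}^{-1}]$. The full rotation $\tau_V=[V,\mathrm{id}_{V\otimes V}]$ is natural in $V$.

Let $\mathrm{Hom}_X$ denote weight-preserving linear maps. Define $\Psi:\mathcal A(V,V')\to\mathrm{Hom}_X(V,V')\otimes R[X]$ by ordinary partial traces over weight spaces:
$$\Psi[T,\phi]\big|_{V_\lambda}=\sum_\mu q^{-(\lambda,\mu)}x^\mu\,\mathrm{Tr}_{T_\mu}(\phi).$$
This is a functor. If $f$ is the character of $T$, then (2.1) gives the following actions on $V_\lambda$:
$$\text{upper circle}\mapsto f(x),\qquad\text{lower circle}\mapsto f(q^{-2\lambda}x),\qquad\tau\mapsto q^{-(\lambda,\lambda)}x^\lambda.\tag{4.1}$$

Fix a rational linear form $\deg$ on $X$ that is positive on the simple roots. Let $R((X))$ be the ring of series with finitely many terms above each degree. Put
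$$Z=R[X]^W=R[\chi_1,\dots,\chi_r],$$
where $\chi_i$ is the character of $\Lambda^i$. Then $\mathrm{gr}\,Z=R[X^+]$.

**Proposition 4.1.**

1. *$\Psi$ is faithful after every base change, and identifies $\mathcal A(\mathbf 1,\mathbf 1)$ with $Z$. Upper circles make $\mathcal A$ and $\Psi$ linear over $Z$.*
2. *Let $E$ be a commutative $R((X))$-algebra, or the field $k(X)$ for a field $k$. Then*
$$E\otimes_Z\mathcal A(V,V')\cong\mathrm{Hom}_X(V,V')\otimes E.$$

*Proof.* By Lemma 2.1 and (G3), $\mathcal A(V,V')$ has a filtration with quotients $\mathrm{Hom}(\Delta(\lambda)\otimes V,V'\otimes\nabla(\lambda))$. On step $\lambda$, all exponents of $\Psi$ are $\le\lambda$. Up to units, the coefficient of $x^\lambda$ is the map
$$\mathrm{Hom}(\Delta(\lambda)\otimes V,V'\otimes\nabla(\lambda))\to\mathrm{Hom}_X(V,V')\tag{4.2}$$
that inserts the highest weight vector and takes the highest weight coordinate.

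By the universal property of $\Delta(\lambda)$, the source is the space of $U^{\ge0}$-maps $R_\lambda\otimes V\to V'\otimes\nabla(\lambda)$. The target is the same space with $\nabla(\lambda)$ replaced by the dual Verma module, which is coinduced from the torus. The dual Verma module contains $\nabla(\lambda)$, and the two agree to any fixed depth once $\lambda$ is dominant enough. So (4.2) is injective over every ground ring, and is bijective for all $\lambda$ in some set $\lambda_0+X^+$.

This gives faithfulness. It also shows that the classes $[T_\lambda,\mathrm{id}]$ form a basis of $\mathcal A(\mathbf 1,\mathbf 1)$. Part 1 follows.

Now filter $N=\mathcal A(V,V')$ by degree. Then $\mathrm{gr}\,N$ lies between $\mathrm{Hom}_X\otimes x^{\lambda_0}R[X^+]$ and $\mathrm{Hom}_X\otimes R[X^+]$. Let $N'\subset N$ be the free $Z$-module on lifts of $x^{\lambda_0}$ times a basis of $\mathrm{Hom}_X$. The matrix of $\Psi$ on $N'$ is invertible over $R((X))$. By Lemma 2.2, $N/N'$ is killed by an element with monomial symbol, which is a unit in $R((X))$. This proves part 2 for $R((X))$ and its algebras. The case of $k(X)$ follows by descent from $\operatorname{Frac}k((X))$. ∎

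Thus the idempotent completion of $E\otimes_Z\mathcal A$ has objects $L_\lambda$, for $\lambda\in X$, with
$$\mathrm{Hom}(L_\lambda,L_\mu)=\delta_{\lambda\mu}E,\qquad V\cong\bigoplus_\lambda L_\lambda^{\oplus\dim V_\lambda}.\tag{4.3}$$

## 5. Closing the surface

Let $O=A(\text{annulus})$. Filling in the hole gives the evaluation map $\varepsilon:O\to R$, which makes the ground ring a right $O$-module. In Lemmas 5.1–5.3 we work over a field $k$ and drop the subscript.

### 5.1. Two finiteness properties

**Lemma 5.1.** *The $O$-module $k$ has projective dimension at most $d$.*

*Proof.* Here $m=2$. Put
$$\beta=\operatorname{ht}(\lambda_1+\lambda_2+\mu_1-\mu_2)=w_1+2w_2-\operatorname{ht}(\mu_1+\mu_2)\ge0.$$
The total weight $\mu_1+\mu_2$ grades $O$. So by Lemma 3.1, $\beta$ defines an algebra filtration. The associated graded product is the slotwise flag product, twisted by scalars.

Let $\kappa_i$ be the pair consisting of the lowest column of height $n-i$ and the highest column of height $i$. Put $K_i=b_{\kappa_i}$. Then $\beta(\kappa_i)=0$ and $\varepsilon(K_i)\ne0$.

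By (2.1), highest and lowest vectors commute up to scalars with homogeneous elements of the flag algebra. Hence $K_ib_\gamma$ is a nonzero multiple of $b_\gamma K_i$, modulo terms of smaller $\beta$. Induction on $\beta$ shows that the $K_i$ generate an Ore set. Let $O'$ be the localization, with the induced filtration.

The Gelfand–Tsetlin inequalities come in two families of $n(n-1)/2$ each. Inverting the highest columns removes one family, and inverting the lowest columns removes the other. The remaining inequalities give free coordinates. Thus
$$\Gamma_++\textstyle\sum_i\mathbb Z\kappa_i\cong\mathbb Z^r\times\mathbb N^{d-r}.$$
The ring $\mathrm{gr}_\beta O'$ is graded by shape and by $\beta$. Filter it by $w_3$, adding a linear function of the shape so that the $K_i$ have degree zero, and a large multiple of $\beta$ so that all degrees are nonnegative.

The resulting graded ring is a quantum affine space on $d$ variables, with $r$ of them inverted. It has global dimension at most $d$, and hence so does $O'$ [MR, §§7.5–7.6]. Finally, $k$ is an $O'$-module, $O'$ is flat over $O$, and $O$ is noetherian. ∎

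Let $\mathcal D$ be the category of right $O$-modules in $\mathcal C_k$. By adjunction, $\mathrm{Ext}_{\mathcal D}(V\otimes O,N)=\mathrm{Ext}_{\mathcal C}(V,N)$.

**Lemma 5.2.** *There is $j_0$ such that $\mathrm{Ext}^j_{\mathcal D}(k,N)=0$ for all $j>j_0$ and all good $N\in\mathcal D$.*

*Proof.* Call a bounded complex *small* if it has the property asserted for $k$. Small complexes are closed under shifts, cones and summands. By induction on highest weights, every finite-dimensional $V$ lies in the triangulated category generated by Weyl modules. So $V\otimes O$ is small.

Let $O_j$ be the span of the matrix coefficients of $(\Lambda^1)^{\otimes j}$. Put $\tilde O=\bigoplus_jO_jz^j\subset O[z]$, the reflection equation algebra. Then $\tilde O/(z^n-1)=O$, and $\tilde O$ is noetherian by the leading-term argument of §3. It is a cocycle twist of $\mathcal O_q(M_n)$. The two connected graded algebras therefore have isomorphic bar complexes, and $\tilde O$ has finite global dimension.

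Resolve a finitely generated graded equivariant $\tilde O$-module by modules $V\otimes\tilde O$, with $V$ graded and finite-dimensional. Some syzygy is graded free. Filtering it by the degrees of its generators gives finitely many quotients of the same form $V\otimes\tilde O$. Reduction modulo $z^n-1$ is exact on graded modules. Hence the reduction of any such module is small.

Apply this to $k[z]$, with the action given by $\varepsilon$. It shows that $k[z]/(z^n-1)$ is small. Multiplication by $z-1$ on this module has kernel and cokernel $k$. So some $\theta\in\mathrm{Ext}^2_{\mathcal D}(k,k)$ has a small cone, and every power of $\theta$ has one too.

By Lemma 5.1, $k\otimes_O^Lk$ has finite-dimensional total homology. Therefore
$$\mathrm{Ext}^j_{\mathcal D}(k,k)=\mathrm{Ext}^j_{\mathcal C}(k\otimes^L_Ok,k)=0\qquad(j\gg0).$$
So a power of $\theta$ vanishes. A shift of $k$ is then a summand of its cone, and $k$ is small. ∎

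### 5.2. The moment map

**Lemma 5.3.** *Let $v$ be a root of unity, and twist the product of $A=H^{\otimes s}$ by the bicharacter of (G5). Then $k[G^s]$ is a central subalgebra, and $A$ is finitely generated and projective over it.*

*Proof.* The construction of §3, carried out in $\mathrm{Rep}\,G$, gives $k[G^s]$. The functor $\mathrm{Fr}$ embeds this algebra in $A$. It is central because strands labelled by $\mathrm{Fr}\,Y$ pass through all other strands, and braiding with them is the flip.

If $\gamma$ is a pair of columns, then $b_{n\ell\gamma}$ is an extremal matrix coefficient of some $\mathrm{Fr}\,\nabla(n\varpi_i)$. It therefore lies in $k[G^s]$. So, for the filtration of Lemma 3.2, $\mathrm{gr}\,k[G^s]$ contains the monoid algebra of $n\ell\Gamma_+$.

Decompose $\mathrm{gr}\,A$ by cosets of $n\ell\Gamma$. As a module over that monoid algebra, it is isomorphic to the untwisted ring $k[\Gamma_+]$. By Hochster's theorem [Ho], this is a finite Cohen–Macaulay module of dimension $sd$. Lifting a homogeneous system of parameters makes $A$ finite and free over a polynomial subring of $k[G^s]$ in $sd$ variables. Thus $A$ is maximal Cohen–Macaulay over the regular ring $k[G^s]$, hence projective. ∎

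From here to the end of §7, $\Sigma$ is closed of genus $g\ge2$. Let $\Sigma^\circ$ be $\Sigma$ minus a disc, and put $A=A(\Sigma^\circ)$. The boundary collar induces the moment map $O\to A$. Put $M=R\otimes_OA$.

Fix an oriented curve $\mathsf c\subset\Sigma^\circ$ that separates $\Sigma$ into surfaces $\Sigma_1,\Sigma_2$ of positive genus. Let $Z$ act on $\mathrm{Sk}(\Sigma)$ by left multiplication by skeins along $\mathsf c$. Whenever we take $k=\bar{\mathbb F}_p$, both $p$ and $v\in k^\times$ are arbitrary.

**Proposition 5.4.**

1. *For every field $k$, $\mathrm{Tor}_i^{O_k}(k,A_k)=0$ for $i>0$.*
2. *If $k=\bar{\mathbb F}_p$, every nonzero $f\in k[\ell Q]^W$, placed along $\mathsf c$, lies in $k[G^{2g}]$ and acts injectively on $M_k$.*

*Proof.* First let $k=\bar{\mathbb F}_p$. Twisting by a bicharacter does not change Tor groups of $Q$-graded modules, or multiplication by elements of weight zero. So we may use Lemma 5.3. On $k[G]\subset O_k$, the moment map is pullback along the product of commutators, and $\varepsilon$ is evaluation at $1$. All the Tor groups are therefore supported on
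$$\mathcal Y=\mathrm{Hom}(\pi_1\Sigma,G)\subset G^{2g}.$$

The set $\mathcal Y$ is the image, under a finite map, of the varieties
$$\mathcal Y_\zeta=\Big\{\prod_i[a_i,b_i]=\zeta\Big\}\subset SL_n^{2g},\qquad\zeta\text{ central}.$$
Each $\mathcal Y_\zeta$ is irreducible of dimension $(2g-1)d$, by the following standard count (compare [LS]). The group $SL_n(\mathbb F_t)$ has $O(t^r)$ irreducible characters. For large $t$, the nontrivial ones have degree at least a constant times $t^r$. Frobenius's formula gives
$$|\mathcal Y_\zeta(\mathbb F_t)|=|SL_n(\mathbb F_t)|^{2g-1}\sum_\chi\frac{\chi(\zeta^{-1})}{\chi(1)^{2g-1}}\sim t^{(2g-1)d}.$$
Every component has dimension at least $(2g-1)d$, so the Lang–Weil estimate proves the claim.

By Lemma 5.1, the Tor groups are the homology of a complex of finitely generated projective $A_k$-modules of length at most $d$. Its terms are projective over $k[G^{2g}]$, and its homology is supported in codimension $d$. The Peskine–Szpiro acyclicity lemma shows that the higher homology vanishes.

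It follows that $M_k$ has projective dimension at most $d$ over $k[G^{2g}]$. Its associated primes are therefore generic points of components of $\mathcal Y$.

Characters of the modules $\mathrm{Fr}\,Y$ span $k[\ell Q]^W$. So $f$, placed along $\mathsf c$, is a nonzero class function on $G$ evaluated on the holonomy along $\mathsf c$. Every element of $SL_n(k)$ is a commutator, so this holonomy maps each $\mathcal Y_\zeta$ onto $SL_n$. Thus $f$ lies in no associated prime of $M_k$. This proves part 2.

For part 1 in general, resolve $R$ by finitely generated free $O$-modules and tensor with $A$. Reduce modulo a prime $\mathfrak p\subset R$. By generic freeness, homology in a given degree is free and commutes with base change over a dense open subset of $\operatorname{Spec}R/\mathfrak p$. That subset contains a closed point, whose residue field is finite. So the homology vanishes at $\mathfrak p$ as well. ∎

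### 5.3. Flatness

**Proposition 5.5.** *Theorem B holds, and $\mathrm{Sk}(\Sigma)$ is flat over $R$. For $k=\bar{\mathbb F}_p$, the module $\mathrm{Sk}_k(\Sigma)$ is torsion-free over $Z_k$.*

*Proof.* We obtain $\Sigma\times[0,1]$ from $\Sigma^\circ\times[0,1]$ by attaching a ball along the collar annulus. By (3.1),
$$\mathrm{Sk}(\Sigma)=\int^{V\in\mathcal A}\mathrm{Hom}(\mathbf 1,V\otimes A)\otimes\mathrm{Hom}_O(V\otimes O,R).$$
Resolve the second functor by countable sums of representable functors. This gives a complex $K_\bullet=V_\bullet\otimes O\to R$, where each $V_j$ is a countable sum of objects of $\mathcal T$. It becomes exact under $\mathrm{Hom}(T,-)$ for every $T\in\mathcal T$. These exact complexes consist of free $R$-modules, so they stay exact after base change. The complex
$$C_\bullet=(K_\bullet\otimes_OA)^{\rm inv}=(V_\bullet\otimes A)^{\rm inv}$$
consists of free $R$-modules, commutes with base change, and has $H_0=\mathrm{Sk}(\Sigma)$.

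Now work over a field $k$. We claim that $K_\bullet\to k$ is a resolution with good syzygies $\Omega_j$, starting from $\Omega_0=k$. Suppose $\Omega_j$ is good. The map $K_j\to\Omega_j$ is onto under every $\mathrm{Hom}(T,-)$, so it is onto. Its kernel $\Omega_{j+1}$ satisfies
$$\mathrm{Ext}^1(T,\Omega_{j+1})=0,\qquad\mathrm{Ext}^2(\Delta(\mu),\Omega_{j+1})=0.$$
The injection $\Delta(\lambda)\to T_\lambda$ then gives $\mathrm{Ext}^1(\Delta(\lambda),\Omega_{j+1})=0$. This proves the claim.

By dimension shifting and Lemma 5.2, for large $j$ we have
$$\mathrm{Ext}^1_{\mathcal D}(\Omega_j,\Omega_{j+1})=\mathrm{Ext}^{j+1}_{\mathcal D}(k,\Omega_{j+1})=0.$$
Then $\Omega_j\otimes_OA$ is a summand of $V_j\otimes A$, so it is good. Proposition 5.4 gives exact sequences
$$0\to\Omega_{j+1}\otimes_OA\to V_j\otimes A\to\Omega_j\otimes_OA\to0.$$
By descending induction all their terms are good, including $M_k$. Taking invariants therefore preserves these sequences. So $C_\bullet\otimes k$ is a resolution of $M_k^{\rm inv}$, which proves Theorem B.

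Next we show that $H_i(C_\bullet\otimes N)=0$ for all $i>0$ and all $R$-modules $N$. Use noetherian induction on the support. It suffices to treat $N=R/\mathfrak p$. This embeds in its fraction field, and the quotient is a union of modules of smaller support. The long exact sequence gives the vanishing. Hence $H_0(C_\bullet)$ is flat.

Finally, every nonzero element of $Z_k$ divides a nonzero element of $k[\ell Q]^W$. The latter is central in $\mathrm{Sk}_k(\Sigma)$, and acts injectively on $M_k\supset\mathrm{Sk}_k(\Sigma)$. ∎

## 6. Freeness

Put $A_i=A(\Sigma_i)$ for $i=1,2$. The skein modules of the two sides, with label $V$ on $\mathsf c$, are
$$\mathcal P_1(V)=\mathrm{Hom}(V,A_1),\qquad \mathcal P_2(V)=\mathrm{Hom}(V^*,A_2).$$
They are a contravariant and a covariant functor on $\mathcal A$, and $\mathrm{Sk}(\Sigma)$ is their coend. The ring $Z$ acts on them through left multiplication on $A_i$ by boundary curves. For $E$ as in Proposition 4.1, formula (4.3) gives
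$$E\otimes_Z\mathrm{Sk}(\Sigma)=\bigoplus_{\lambda\in X}\mathcal P_1(L_\lambda)\otimes_E\mathcal P_2(L_\lambda).\tag{6.1}$$
Here $\mathcal P_i(L_\lambda)$ is a summand of $E\otimes_Z\mathcal P_i(V)$, for any $V$ that has $\lambda$ as a weight.

The next computation drives both parts of Theorem A.

**Lemma 6.1.** *The form $\deg$ on $X$ can be chosen so that both $A_1$ and $A_2$ have filtrations with the following properties.*

1. *The associated graded ring is a twisted monoid algebra of $\Gamma_+$.*
2. *The map from $Z$ preserves degrees. There is a homomorphism $\iota:X\to\Gamma$ such that the symbol of $\chi_j$ is a unit times the monomial $\iota(\varpi_j)$.*
3. *There is a homomorphism $\pi:\Gamma\to X$ with $\pi\iota=\mathrm{id}$ and $\pi(\Gamma_+)\subset X^+$.*

*Proof.* Consider one side, of genus $h$, so that $m=4h\ge4$. The diagram automorphism of $U$ induces an algebra automorphism exchanging $\chi_j$ and $\chi_{n-j}$. So we may orient the boundary as we like.

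The boundary curve runs twice along each band. In the disc it consists of cups joining consecutive slots, and one cup joining slots $1$ and $m$. For $\chi_j$, each slot carries $\Lambda^{n-j}\otimes\Lambda^j$.

Expand the cups in weight vectors. Exactly one term maximizes $w_2$: every cup has its highest vector in its earlier slot and its lowest vector in its later slot. Define $\iota(\varpi_j)$ to be the resulting leading exponent. It consists of the following columns.

| slot | columns |
|---|---|
| $1$ | $\{1,\dots,n-j\}$ and $\{1,\dots,j\}$ |
| $2,\dots,m-1$ | $\{j+1,\dots,n\}$ and $\{1,\dots,j\}$ |
| $m$ | $\{j+1,\dots,n\}$ and $\{n-j+1,\dots,n\}$ |

Let the $\varpi_j$-coordinate of $\pi(\gamma)$ be the number of entries $j+1$ in the first row of $P_2$. This gives property 3.

Take $L_1\gg L_2\gg1$ in Lemma 3.2, large enough that these leading terms are the symbols of the $\chi_j$. The table gives
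$$w(\iota\varpi_j)=j(n-j)\big(2mL_1+2(m-1)L_2-n-(m-2)j\big).$$
Divide $w$ by $m-2$ and adjust $L_1$. On both sides we can then arrange that $w(\iota\varpi_j)=j(n-j)(L-j)$, with the same large $L$. Define $\deg\varpi_j$ by this formula. Since $\operatorname{ht}\varpi_j=j(n-j)$, this form is positive on simple roots for large $L$. ∎

**Lemma 6.2.** *Let $k$ be a field, and put $Z'=k[eX]^W$ for some integer $e\ge1$. Every finitely generated $Z'$-submodule $N\subset A_{i,k}$ contains elements whose symbols are independent over $\mathrm{gr}\,Z'$ and which span $N$ up to torsion.*

*Proof.* The ring $\mathrm{gr}\,A_{i,k}$ lies in a quantum torus on $\Gamma=\iota X\oplus\ker\pi$. It lies in the span of the monomials with $\pi(\gamma)\in X^+$. That span is free over $k[X^+]$, and hence over $\mathrm{gr}\,Z'=k[eX^+]$.

Elements with independent symbols are independent, so $\mathrm{gr}\,N$ has finite rank. A finite-rank submodule of a free module over a noetherian domain is finitely generated. Lift a maximal independent homogeneous family in $\mathrm{gr}\,N$, and apply Lemma 2.2 to the quotient of $N$ by the span of the lifts. ∎

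**Lemma 6.3.** *There is a family of $R$-linear functionals on $\mathrm{Sk}(\Sigma)$ that separates the points of $\mathrm{Sk}_k(\Sigma)$ for every $k=\bar{\mathbb F}_p$.*

*Proof.* Invert $\chi_1\cdots\chi_r$ in $Z$ and in the $Z$-module $A_i$, and complete with respect to degree. The ring becomes $R((X))$, as one checks on associated graded rings. By Lemma 6.1, the associated graded of the module is free over $R[X]$ on a set of monomials. So the completed module is topologically free.

Its coordinates are $Z$-linear maps $A_i\to R((X))$, compatible with base change to $k$. Elements of $A_{i,k}$ with independent symbols have coordinate vectors that are independent over $k((X))$. Put $E=\operatorname{Frac}k((X))$. By Lemma 6.2, the coordinates separate the points of $E\otimes_ZA_i$.

Evaluating on a basis of $V$ or $V^*$ gives $Z$-linear maps $\mathcal P_i(V)\to R((X))$ that separate the points of $E\otimes_Z\mathcal P_i(V)$. Restrict them to the summands $\mathcal P_i(L_\lambda)$ over $R((X))$, and take tensor products. By (6.1) we obtain maps $\mathrm{Sk}(\Sigma)\to R((X))$ that separate the points of $E\otimes_Z\mathrm{Sk}(\Sigma)$.

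This space contains $\mathrm{Sk}_k(\Sigma)$, by Proposition 5.5. Take the coefficients of the monomials $x^\mu$. ∎

**Lemma 6.4.** *Let $S$ be a countably generated $R$-module with a map $S\to R^I$. If $S/\mathfrak pS\to(R/\mathfrak p)^I$ is injective for every prime $\mathfrak p$, then $S$ is free.*

*Proof.* Induction on a prime filtration shows that $S\otimes N\to N^I$ is injective for every finitely generated $N$. So $S$ is a pure submodule of $R^I$. The latter is flat and Mittag-Leffler because $R$ is noetherian, and $S$ inherits both properties. A countably generated flat Mittag-Leffler module is projective [RG]. Projective $R$-modules are free [Ba, Sw]. ∎

*Proof of Theorem A(1) for $g\ge2$.* Let $0\ne y\in\mathrm{Sk}(\Sigma)\otimes R/\mathfrak p$. By flatness and Theorem B, the image of $y$ in $M$ is nonzero over the fraction field of $R/\mathfrak p$. By generic freeness of $M$, it stays nonzero at some closed point. A functional from Lemma 6.3 is nonzero on $y$ at that point, and hence over $R/\mathfrak p$. Apply Lemma 6.4. ∎

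## 7. Zero divisors

Since $\mathrm{Sk}(\Sigma)$ is free, it suffices to prove Theorem A(2) for $k=\bar{\mathbb F}_p$. Indeed, suppose $yy'=0$ over some domain, with $y,y'\ne0$. Take the $R$-algebra generated by their coordinates and the inverse of one nonzero coordinate of each. Reduction modulo a maximal ideal gives zero divisors over a finite field.

So let $k=\bar{\mathbb F}_p$, and drop the subscript $k$. Choose $e$ with $v^e=1$, and put
$$Z_0=k[eX]^W,\qquad F_0=k(eX),\qquad F=k(X).$$
By Galois descent, $F=F_0\otimes_{Z_0}Z$. By (4.1) and the faithfulness of $\Psi$, upper and lower circles labelled by $Z_0$ agree. Hence $Z_0$ is central in $A_i$ and in $\mathrm{Sk}(\Sigma)$. So
$$\tilde S=F\otimes_Z\mathrm{Sk}(\Sigma)=F_0\otimes_{Z_0}\mathrm{Sk}(\Sigma)$$
is an algebra. It contains $\mathrm{Sk}(\Sigma)$ by Proposition 5.5. Write $\tilde S_\lambda$ for the summands in (6.1).

**Lemma 7.1.** *The rings $F_0\otimes_{Z_0}A_i$ and $\tilde S_0=F\otimes_Z\mathrm{Sk}(\Sigma_1)\otimes_Z\mathrm{Sk}(\Sigma_2)$ are domains.*

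*Proof.* We begin with a general observation. Let $B,B'$ be algebras over a field $K$, with multiplicative degree functions that agree on $K$. Suppose every finite-dimensional subspace of $B$ has a basis whose symbols are independent over $\mathrm{gr}\,K$. Then the tensor product filtration is separated, and
$$\mathrm{gr}(B\otimes_KB')=\mathrm{gr}\,B\otimes_{\mathrm{gr}K}\mathrm{gr}\,B'.\tag{7.1}$$
To see this, write a tensor as $\sum y_a\otimes y'_a$ with the $\sigma(y_a)$ independent. Given any other expression for it, extend the $y_a$ to a family with independent symbols whose span contains the first factors of that expression. Comparing coefficients shows that the other expression has degree at least $\max(\deg y_a+\deg y'_a)$. This gives both assertions. In particular, if the right side of (7.1) is a domain, so is $B\otimes_KB'$.

By Lemma 6.2, this applies with $K=\operatorname{Frac}Z_0$, $B=K\otimes_{Z_0}A_i$ and $B'=F_0$. Here $\mathrm{gr}\,F_0=\mathrm{gr}\,K$, since both are the homogeneous localization of $k[eX^+]$. The first assertion follows.

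Now take $K=\operatorname{Frac}Z$, so that $\mathrm{gr}\,F=\mathrm{gr}\,K$. Boundary curves are central in $\mathrm{Sk}(\Sigma_i)$. Thus $\mathrm{gr}\,\mathrm{Sk}(\Sigma_i)$ lies in the centralizer of $k[\iota X]$ in the quantum torus on $\Gamma$. The retraction $\pi$ splits this centralizer as $k[X]\otimes_k\mathbb T_i$, where $\mathbb T_i$ is a quantum torus.

Apply (7.1) twice, again using Lemma 6.2. We obtain
$$\mathrm{gr}\,\tilde S_0\subset\mathrm{gr}\,K\otimes_k\mathbb T_1\otimes_k\mathbb T_2,$$
and the right side is a domain. ∎

Stacking makes $\mathcal A$ a rigid monoidal category, with $\tau_{V\otimes V'}=\tau_V\otimes\tau_{V'}$. The tensor product is $Z_0$-bilinear. It therefore extends to $F_0\otimes_{Z_0}\mathcal A=F\otimes_Z\mathcal A$ and to its idempotent completion, which is semisimple.

**Lemma 7.2.** $L_\lambda\otimes L_\mu\cong L_{\lambda+\mu}$.

*Proof.* The unit is a summand of $L_\lambda^*\otimes L_\lambda$, so $L_\lambda\otimes L_\mu\ne0$. By (4.3), $V\otimes V'$ has length $\dim V\cdot\dim V'$. Hence every $L_\lambda\otimes L_\mu$ is simple.

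Tensoring with an identity maps $\mathrm{End}(L_\lambda)=F$ and $\mathrm{End}(L_\mu)=F$ to $\mathrm{End}(L_\lambda\otimes L_\mu)=F$. Both maps are automorphisms of $F$ over $F_0$, so they multiply each monomial by a root of unity. Thus $\tau$ acts on $L_\lambda\otimes L_\mu$ by an element of $k^\times x^{\lambda+\mu}$. By (4.1), this identifies the object. ∎

*Proof of Theorem A(2) for $g\ge2$.* The product in $\tilde S$ is induced by the stacking maps
$$\mathcal P_i(L_\lambda)\times\mathcal P_i(L_\mu)\to\mathcal P_i(L_\lambda\otimes L_\mu).\tag{7.2}$$
So by Lemma 7.2, $\tilde S$ is graded by $X$.

Under (7.2), nonzero elements have nonzero product. Indeed, they are nonzero linear maps from objects of $\mathcal T$ to the domain $F_0\otimes_{Z_0}A_i$. Up to a braiding isomorphism on the source, their product is obtained by multiplying values.

It follows that $\{\lambda:\mathcal P_i(L_\lambda)\ne0\}$ is a submonoid of $X$. The action of $W$ on $F_0$ fixes $\tau$, so it carries $L_\lambda$ to $L_{w\lambda}$. The submonoid is therefore $W$-stable. Since $\sum_ww\lambda=0$, it is a group.

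Let $0\ne y\in\tilde S_\lambda$. Choose nonzero elements $u_i\in\mathcal P_i(L_{-\lambda})$, and put $u=u_1\otimes u_2$. Left multiplication by $u$ on $\tilde S_\lambda$ is the tensor product of two injective maps. Both are semilinear for the same automorphism of the field $F$. So $uy\ne0$, and in the same way $yu\ne0$.

Given nonzero homogeneous $y,y'$, we can thus find $u,u'$ such that $uy$ and $y'u'$ are nonzero elements of the domain $\tilde S_0$. Hence $yy'\ne0$. Since $X$ can be totally ordered, $\tilde S$ is a domain. ∎

## 8. The torus

The skein module of the torus $\mathbb T^2$ is the trace of $\mathcal A$, that is, the sum of the modules $\mathcal A(V,V)$ modulo commutators. So there is a $Z$-linear map
$$\mathrm{Tr}:\mathrm{Sk}(\mathbb T^2)\to\bigoplus_{\lambda\in X}R[X]\,y^\lambda,\qquad[\phi]\mapsto\sum_\lambda\mathrm{tr}\big(\Psi(\phi)|_{V_\lambda}\big)y^\lambda.$$
We show that it is injective over every domain.

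Let $\mathcal S$ be the affine $q$-Schur algebra with idempotents $1_a$, where $a\in\mathbb N^m$ has sum $D$ and $m>D\ge3$. We use three known results.

**(S1)** Over $R$, the algebra $\mathcal S$ is generated by the $1_a$ and the divided powers of $E_i,F_i$ for $i\in\mathbb Z/m$. Over the fraction field it is presented by the relations of modified quantum affine $\mathfrak{sl}_m$, with weights outside $\mathbb N^m$ set to zero [Lu2, SV, DG].

**(S2)** Let $a$ be a partition. Let $J$ be the ideal generated by the $1_{a'}$ with $\sum a_i'^2>\sum a_i^2$. Then $1_a(\mathcal S/J)1_a$ is the representation ring of $\prod_iGL_{a_i-a_{i+1}}$, with coefficients in $R$ [Mc, Na, DY]. This is a localization of a polynomial ring in $a_1$ variables.

**(S3)** Send $a$ to $\Lambda^{a_1}\otimes\cdots\otimes\Lambda^{a_m}$, and send the divided powers to the rungs of an annular ladder. The relations in (S1) then hold in $\mathcal A$ [Qu, CK]. The rungs with $i\ne0$ generate all $\mathcal T$-morphisms between these objects over $R$ [CKM, El, Do].

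The morphism modules of $\mathcal A$ are torsion-free, so (S1) and (S3) give a functor $\mathcal S\to\mathcal A$ over $R$. Rescale $E_0$ and $F_0$ by $z$ and $z^{-1}$ to obtain $\Phi:\mathcal S\to\mathcal A[z^{\pm1}]$.

**Lemma 8.1.** *Let $k$ be a domain. Suppose $\phi\in\mathcal A_k(T_\lambda,T_\lambda)$, and $\Psi(\phi)$ vanishes on the highest weight line. Then $\phi$ is a sum of morphisms that factor through objects $T_\mu$ with $\operatorname{ht}\mu<\operatorname{ht}\lambda$.*

*Proof.* Write $\phi$ as a sum of classes $[T_\nu,\psi]$. Different classes of $\nu$ in $X/Q$ give different exponents under $\Psi$. So we may assume that all the $\nu$ lie in one class.

Represent $T_\lambda$ by the partition
$$a=(n,\dots,n,\ \text{column heights of }\lambda,\ 0,\dots,0),$$
with many entries $n$ and many more zeros.

The morphism $[T_\nu,\psi]$ creates $T_\nu^*\otimes T_\nu$, applies $\psi$, carries $T_\nu^*$ around the annulus, and cancels the pair. Identify $T_\nu^*$ with $T_{\nu^*}$, and create the pair from spare copies of $\Lambda^n$. The planar steps are then ladders, by (S3). Carrying a strand around the annulus is a sequence of rungs into empty positions.

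So a power of $z$ times $[T_\nu,\psi]$ lies in $\Phi(1_a\mathcal S1_a)$. Modulo $n$, its exponent depends only on the class of $\nu$. Carrying a copy of $\Lambda^n$ around shows that $z^{\pm n}$ lies in the image too. Hence, for sufficient padding,
$$\Phi(u)=z^j\phi\quad\text{for some }u\in1_a\mathcal S_k1_a,$$
and the image also contains a power of $z$ times each upper circle $\chi_i$.

The object attached to $a'$ is zero or has highest weight of height $nD-\sum a_i'^2$. So the action of $\Psi\Phi$ on the highest weight line of $T_\lambda$ kills $J$. It defines a homomorphism
$$k\otimes1_a(\mathcal S/J)1_a\to k[X][z^{\pm1}].$$
By (S2), the source is a domain of transcendence degree $n$ over $k$. The image contains $n$ algebraically independent elements, namely $z^n$ and the multiples of the $\chi_i$ just found. So the homomorphism is injective. It kills $u$, and therefore $u\in J_k$. ∎

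Now let $\sum_\lambda[\phi_\lambda]$ lie in the kernel of $\mathrm{Tr}$ over a domain $k$, with $\phi_\lambda\in\mathcal A_k(T_\lambda,T_\lambda)$. For $\lambda$ of maximal height, the coefficient of $y^\lambda$ is the action of $\Psi(\phi_\lambda)$ on the highest weight line. Lemma 8.1 and the trace relation replace $[\phi_\lambda]$ by terms of smaller height. By induction the element is zero.

So $\mathrm{Tr}$ is injective over every domain. By Lemma 6.4, $\mathrm{Sk}(\mathbb T^2)$ is free.

For zero divisors we again reduce to $k=\bar{\mathbb F}_p$. Injectivity of $\mathrm{Tr}$ shows that $\mathrm{Sk}_k(\mathbb T^2)$ is torsion-free over $Z_k$. By (4.3), it embeds in the algebra
$$F\otimes_Z\mathrm{Sk}(\mathbb T^2)=\bigoplus_\lambda\mathrm{End}(L_\lambda),$$
whose product is the tensor product of endomorphisms. By Lemma 7.2, this algebra is $X$-graded, and nonzero homogeneous elements have nonzero product. So it is a domain.

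Finally, $\mathrm{Sk}(S^2)=R$. This completes the proof of Theorem A. ∎

## 9. Proof of Corollary C

Every $\mathrm{Sk}_k(\Sigma)$ is a quotient of $A_k^{\rm inv}$ for some surface with boundary. Let $A'$ be the largest submodule of $A_k$ in the image of $\mathrm{Fr}$. It is a $G$-equivariant $k[G^s]$-module, and it is finitely generated by Lemma 5.3.

By geometric reductivity of $G$, the ring $k[G^s]^G$ is finitely generated, and $A_k^{\rm inv}=(A')^G$ is a finite module over it. This subring is central. So $\mathrm{Sk}_k(\Sigma)$ is finitely generated and finite over its centre, and it is a domain by Theorem A.

The statement about representations holds for every prime, finitely generated algebra over an algebraically closed field that is finite over its centre [FKL]. ∎
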